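\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\hgt}{ht}

\title[Polynomial reconstruction of graphs of large degree]%
{On graphs of large degree and \\ the reconstruction of the characteristic polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1973, Cvetkovi\'c asked whether the characteristic polynomial of a graph on at least three vertices is determined by the characteristic polynomials of its vertex-deleted subgraphs.
We show that the answer is yes for every graph whose minimum degree exceeds an absolute constant.
More precisely, counterexamples of minimum degree at least $16$ have bounded maximum degree.
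\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite simple graph with adjacency matrix $A$, and write $\chi_G(x)=\det(xI-A)$.
The \textbf{polynomial deck} of $G$ is the multiset of the polynomials $\chi_{G-v}(x)$, where $v$ runs over the vertices of $G$.
We call $G$ \textbf{polynomial reconstructible} if every graph with the same polynomial deck has the same characteristic polynomial.
Since $\chi_G'(x)=\sum_v\chi_{G-v}(x)$, only the constant term is in question.

The \textbf{polynomial reconstruction problem}, posed by Cvetkovi\'c in 1973 (see \cite{GC75}), asks whether every graph on at least three vertices is polynomial reconstructible.
Schwenk~\cite{Schwenk79} suspected that counterexamples exist, but none has been found.
With more information the answer is positive.
Tutte~\cite{Tutte79} recovered $\chi_G(x)$ from the isomorphism types of the graphs $G-v$, and Hagos~\cite{Hagos00} recovered it from the characteristic polynomials of these graphs and of their complements.
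The analogous question for hypergraphs has a negative answer~\cite{CO}.

For the problem itself, the known positive results concern special families.
These include regular graphs~\cite{GC75}, trees and graphs on at most ten vertices~\cite{CL98}, unicyclic graphs~\cite{SS07}, and certain bipartite or disconnected graphs; see the survey of Sciriha and Stani\'c~\cite{SS23}.
More recently, Spier~\cite{Spier} showed that the polynomial deck determines the constant term modulo $2$, and modulo $4$ when the order is even.
He also settled the case of graphs with no $4$-cycle whose walk matrix has rank at most $2$.

Our main contribution is to solve the problem for all graphs of large degree.

\begin{theorem}\label{thm:main}
There is an absolute constant $\Delta_0$ such that every graph with minimum degree at least $16$ and maximum degree at least $\Delta_0$ is polynomial reconstructible.
\end{theorem}

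\begin{corollary}\label{cor:main}
There is an absolute constant $\delta_0$ such that every graph with minimum degree at least $\delta_0$ is polynomial reconstructible.
\end{corollary}

The constants do not depend on the order $n$ of the graph, and no structure is assumed.
We do not know of an earlier result of this kind, even for minimum degree at least $n/2$.
The problem remains open for the graphs not covered by Theorem~\ref{thm:main}.

Our approach comes from the way in which Greaves and Yatsyna~\cite{GY19} rule out candidates for the characteristic polynomial of a Seidel matrix.
They convert the characteristic polynomials of principal submatrices into angles, and they use the fact that a totally positive integer polynomial of small trace is severely restricted.
We use both ideas, though not their congruences.
If two graphs with adjacency matrices $A$ and $B$ form a counterexample, then the angles show that their Perron vectors almost coincide.
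This gives $B-A$ a nonzero eigenvalue that is as small as the trace of $(B-A)^2$ permits, which determines the spectra of $A$, $B$, and $B-A$ asymptotically.
A second use of total positivity shows that $A$ and $B$ almost commute, and this is incompatible with the three spectra.

The paper is organised as follows.
In Section~\ref{sec:small}, we produce the small eigenvalue.
In Section~\ref{sec:spectra}, we find the three spectra.
Section~\ref{sec:den} contains a general result on rational matrices with small denominator, which we apply in Section~\ref{sec:nonexist} to prove Theorem~\ref{thm:main}.
We end with some remarks on the remaining cases.

Throughout, $\|\cdot\|$ denotes the Euclidean norm of a vector or the operator norm of a matrix, and $\|\cdot\|_F$ denotes the Frobenius norm.
The singular values of a matrix $X$ are $\sigma_1(X)\geqslant\sigma_2(X)\geqslant\cdots$, and its Moore--Penrose inverse is $X^+$.

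\section{A small eigenvalue from the polynomial deck}\label{sec:small}

In this section we show that a counterexample gives rise to an integer matrix with a very small nonzero eigenvalue.

Let $G$ and $H$ be graphs on $V=\{1,\dots,n\}$, where $n\geqslant3$.
We call $(G,H)$ a \textbf{counterexample pair} if $\chi_{G-v}(x)=\chi_{H-v}(x)$ for all $v\in V$ and $\chi_G(x)-\chi_H(x)$ is a positive constant $c$.
Every graph of order at least $3$ that is not polynomial reconstructible is, after relabelling, a member of such a pair.

For a counterexample pair we use the following notation.
The adjacency matrices of $G$ and $H$ are $A$ and $B$, the largest eigenvalue of $B$ is $\beta$, and
\[
M=B-A,\qquad \phi_v(x)=\chi_{G-v}(x)=\chi_{H-v}(x).
\]
The number of edges of a graph can be read from the third coefficient of its characteristic polynomial.
Since $n\geqslant 3$, it follows that each vertex $v$ has the same degree $d_v$ in $G$ and in $H$.
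Let $d$ be the average degree.
We recall the standard inequalities $d^2\leqslant\frac1n\sum_vd_v^2\leqslant\beta^2$, $\max_vd_v\leqslant\beta^2$, and $\beta<n$.

\subsection{From angles to an approximate null vector}

If $\lambda$ is a simple eigenvalue of $H$ with unit eigenvector $\mathbf x$, then the angle formula \cite[Section 4.2]{CRS97} gives
\begin{equation}\label{eqn:angle}
x_v^2=\phi_v(\lambda)/\chi_H'(\lambda).
\end{equation}

\begin{lemma}\label{lem:vector}
Let $(G,H)$ be a counterexample pair.
Then $\|A\|<\beta$, the graph $H$ is connected, and $\phi_v(\beta)>0$ for all $v$.
Define $\mathbf y$ by $y_v=\sqrt{\phi_v(\beta)/c}$, and put $\mathbf z=M\mathbf y$.
Then
\[
\mathbf z=(\beta I-A)\mathbf y,\qquad \mathbf y^\top\mathbf z\geqslant1,\qquad\text{and}\qquad
\|\mathbf z\|^2\leqslant\frac{4n^2c}{\min_v\phi_v(\beta)}.
\]
\end{lemma}
\begin{proof}
The largest eigenvalue of $A$ is $\|A\|$, and $\chi_H(\|A\|)=-c<0$.
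Hence $\|A\|<\beta$.
The zeros of $\phi_v(x)$ are eigenvalues of $G-v$, so $\phi_v(\beta)>0$.
If $H$ were disconnected, then $\beta$ would be an eigenvalue of some $H-v$.
Thus $H$ is connected.
By \eqref{eqn:angle}, the vector $\mathbf y$ is a multiple of the Perron vector of $H$, which gives $\mathbf z=(\beta I-A)\mathbf y$.

The matrix $R=(\beta I-A)^{-1}$ is positive definite, and $R_{vv}=\phi_v(\beta)/\chi_G(\beta)=y_v^2$.
By the Cauchy--Schwarz inequality, $y_v^2\leqslant R_{vv}\,\mathbf y^\top R^{-1}\mathbf y$, whence $\mathbf y^\top\mathbf z\geqslant1$.
The diagonal of $(\beta I-A)R=I$ gives $\beta y_v^2=1+\sum_wA_{vw}R_{vw}$.
Since $R_{vw}\leqslant y_vy_w$, we obtain
\[
y_vz_v=1-\sum_wA_{vw}(y_vy_w-R_{vw})\leqslant1.
\]
These $n$ numbers have a positive sum, so $\sum_v|y_vz_v|\leqslant2n$.
Therefore $\|\mathbf z\|\leqslant2n/\min_vy_v$.
\end{proof}

Let $\mu_1,\dots,\mu_r$ be the nonzero eigenvalues of $M$, with $|\mu_1|\leqslant\dots\leqslant|\mu_r|$, and put
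\[
p=|\mu_1\cdots\mu_r|,\qquad k=n-r.
\]
Up to sign, $p$ is a coefficient of the characteristic polynomial of $M$, so it is a positive integer.

\begin{corollary}\label{cor:small}
We have $|\mu_1|\leqslant\|\mathbf z\|^2$ and
$\displaystyle 1\leqslant\|\mathbf z\|^2\prod_{v}(1+2d_v)^{1/2}$.
\end{corollary}
\begin{proof}
The first claim follows from $1\leqslant\mathbf y^\top M\mathbf y=\mathbf z^\top M^+\mathbf z\leqslant\|\mathbf z\|^2/|\mu_1|$.
Since $(M^2)_{vv}\leqslant2d_v$, Hadamard's inequality gives
\[
1\leqslant p^2\leqslant\mu_1^2\det(I+M^2)\leqslant\mu_1^2\prod_v(1+2d_v).\qedhere
\]
\end{proof}

\subsection{A lower bound for $\phi_v(\beta)$}

We call a set $U$ of vertices \textbf{connected} if it induces a connected subgraph.
The next lemma is a variant of the usual greedy construction of a connected dominating set.

\begin{lemma}\label{lem:greedy}
Let $H$ be a connected graph of order $n$ and minimum degree at least $16$.
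Let $h>0$, and let $q$ be the number of vertices of degree less than $h$.
Then each vertex $v$ lies in a connected set $U$ such that every vertex is within distance $3$ of $U$ and
\[
|U|\leqslant1+5n/h+4q/17.
\]
\end{lemma}
\begin{proof}
Let $L$ be the set of vertices of degree less than $h$, and write $\overline U$ for the set of vertices within distance $1$ of $U$.
Start with $U=\{v\}$ and repeat the following step.

If some vertex outside $L$ is at distance $3$, $4$, or $5$ from $U$, then add a shortest path to it.
This adds at most $5$ vertices to $U$ and more than $h$ vertices to $\overline U$.
Otherwise, if some vertex $w$ is at distance $4$ from $U$, then add a shortest path to $w$.
In this case $w$ and all its neighbours lie in $L\setminus\overline U$, so we add $4$ vertices to $U$ and at least $17$ vertices to $\overline U\cap L$.

The two kinds of step occur at most $n/h$ and $q/17$ times respectively.
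When neither is possible, every vertex is within distance $3$ of $U$.
\end{proof}

\begin{lemma}\label{lem:lower}
Let $H$ be a connected graph of order $n$ with largest eigenvalue $\beta\geqslant3$.
Let $U$ be a connected set such that every vertex is within distance $3$ of $U$.
Then, for each $v\in U$, we have
\[
\chi_{H-v}(\beta)\geqslant\beta^{\,n-2|U|-28n/\beta}.
\]
\end{lemma}
\begin{proof}
Let $\mathbf x$ be the Perron vector of $H$.
Adjacent vertices $u$ and $w$ satisfy $x_u\geqslant x_w/\beta$.
For a nonempty set $T$ of vertices, let $B_T$ be the adjacency matrix of $H-T$ and let $\mathbf x_T$ be the restriction of $\mathbf x$ to $H-T$.
The matrix $\beta I-B_T$ has positive determinant and a nonnegative inverse.

Suppose that $w\notin T$ has a neighbour $u\in T$.
Then $(\beta I-B_T)\mathbf x_T\geqslant x_u\mathbf e_w$ entrywise.
Applying the inverse and taking the entry at $w$, we find that
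\[
x_w\geqslant x_u\,\chi_{H-T-w}(\beta)/\chi_{H-T}(\beta).
\]
Hence $\chi_{H-T}(\beta)\geqslant\chi_{H-T-w}(\beta)/\beta$.
Since $U$ is connected, repeating this gives $\chi_{H-v}(\beta)\geqslant\beta^{-|U|}\chi_{H-U}(\beta)$.

For $w\notin U$, the entry $x_w$ is the sum of $\beta^{-3}x_{w_3}$ over all walks $ww_1w_2w_3$.
At least one of these walks meets $U$, and it contributes at least $\beta^{-6}x_w$.
Hence $(B_U/\beta)^3\mathbf x_U\leqslant(1-\beta^{-6})\mathbf x_U$, so each eigenvalue $t$ of $B_U/\beta$ satisfies $|t|\leqslant1-\beta^{-7}$.
By treating $t\leqslant1/2$ and $t>1/2$ separately, we see that
\[
\log(1-t)\geqslant-t-28t^2\log\beta.
\]
These eigenvalues have sum $0$, and the sum of their squares is at most $n/\beta$, since the average degree is at most $\beta$.
Therefore $\chi_{H-U}(\beta)\geqslant\beta^{\,n-|U|-28n/\beta}$.
\end{proof}

\section{The spectra of a putative counterexample}\label{sec:spectra}

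Suppose that Theorem~\ref{thm:main} is false.
Then there is a sequence of counterexample pairs with minimum degree at least $16$ and maximum degree tending to infinity.
In particular, $\beta\to\infty$ and $n\to\infty$.
We fix such a sequence for this section and for Section~\ref{sec:nonexist}, and asymptotic notation refers to it.
Put
\[
s=\sqrt{2d}.
\]

\subsection{An upper bound for the constant $c$}

\begin{lemma}\label{lem:cbound}
Let $\xi$ be a complex number with $\operatorname{Im}\xi>0$.
Then
\[
c\leqslant\left(1+\frac{(|\xi|+n)^2}{(\operatorname{Im}\xi)^2}\right)\min\{|\chi_G(\xi)|,|\chi_H(\xi)|\}.
\]
\end{lemma}
\begin{proof}
Let $\chi$ be $\chi_G$ or $\chi_H$.
Then $\chi'(\xi)/\chi(\xi)=\sum_\lambda1/(\xi-\lambda)$, where the $n$ eigenvalues $\lambda$ lie in $[-n,n]$.
Taking the imaginary part for the lower bound, we have
\[
\frac{n\operatorname{Im}\xi}{(|\xi|+n)^2}\leqslant\left|\frac{\chi'(\xi)}{\chi(\xi)}\right|\leqslant\frac{n}{\operatorname{Im}\xi}.
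\]
Since $\chi_G'=\chi_H'$, each of $|\chi_G(\xi)|$ and $|\chi_H(\xi)|$ is at most $(|\xi|+n)^2/(\operatorname{Im}\xi)^2$ times the other.
Now use $c=\chi_G(\xi)-\chi_H(\xi)$.
\end{proof}

For a probability measure $\rho$ on $\mathbb R$, write $\Phi_\rho(\zeta)=\int\log|\zeta-\lambda|\,\mathrm d\rho(\lambda)$.
The following extremal property of the arcsine law belongs to classical potential theory (see \cite{ST97} for background); we include a proof.

\begin{lemma}\label{lem:potential}
Let $\rho$ be a probability measure on $\mathbb R$ with second moment at most $1/2$.
Suppose that $\Phi_\rho(\zeta)\geqslant\kappa\geqslant-\log2$ whenever $\operatorname{Im}\zeta>0$.
Then $\kappa=-\log2$, the measure $\rho$ is supported on $[-1,1]$, and its second and fourth moments are $1/2$ and $3/8$.
\end{lemma}
\begin{proof}
By monotone convergence, $\Phi_\rho(t)\geqslant\kappa$ for all real $t$.
Let $\omega$ and $\nu$ be the probability measures on $[-1,1]$ with densities $1/(\pi\sqrt{1-t^2})$ and $2\sqrt{1-t^2}/\pi$, and let $T_j$ be the $j$th Chebyshev polynomial.
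For $|\lambda|\leqslant1$ we have the classical identities
\begin{equation}\label{eqn:cheb}
\Phi_\omega(\lambda)=-\log2,\qquad \int\log|\lambda-t|\,T_j(t)\,\mathrm d\omega(t)=-\frac{T_j(\lambda)}{j}\quad(j\geqslant1).
\end{equation}
Since $\mathrm d\nu=(1-T_2)\,\mathrm d\omega$, it follows that $\Phi_\nu(\lambda)=\lambda^2-\frac12-\log2$ for $|\lambda|\leqslant1$.
For $\lambda>1$ we have $\Phi_\nu'(\lambda)=2(\lambda-\sqrt{\lambda^2-1})<2\lambda$.
Hence, by symmetry, $\Phi_\nu(\lambda)<\lambda^2-\frac12-\log2$ for $|\lambda|>1$.
Therefore
\[
\kappa\leqslant\int\Phi_\rho\,\mathrm d\nu=\int\Phi_\nu\,\mathrm d\rho\leqslant\int\lambda^2\,\mathrm d\rho-\tfrac12-\log2\leqslant-\log2.
\]
Equality must hold throughout.
Thus $\rho$ is supported on $[-1,1]$, its second moment is $1/2$, and $\Phi_\rho=-\log2$ almost everywhere on $[-1,1]$.
Integrating this last equation against $T_4\,\mathrm d\omega$ and using \eqref{eqn:cheb} gives $\int T_4\,\mathrm d\rho=0$.
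Since $T_4(t)=8t^4-8t^2+1$, the fourth moment is $3/8$.
\end{proof}

\subsection{The spectra of $A$, $B$, and $M$}

The empirical eigenvalue distributions of $A/s$ and $B/s$ have second moment $1/2$.
Passing to a subsequence, we may assume that both converge weakly, and that $n^{-1}\log(c/s^n)$ tends to a limit $\kappa\in[-\infty,\infty]$.
Define $A_0$ and $B_0$ from $A/s$ and $B/s$ by keeping the eigenvectors and replacing each eigenvalue by the nearest point of $[-1,1]$.

\begin{proposition}\label{pro:AB}
We have $d=(1-o(1))\beta$ and $\|\mathbf z\|^2\leqslant s^{-n}e^{o(n)}$.
Furthermore,
\[
\|A/s-A_0\|_F^2=o(n),\qquad\tr A_0^2=\tfrac12n+o(n),\qquad\tr A_0^4=\tfrac38n+o(n),
\]
and the same three estimates hold for $B$ and $B_0$.
\end{proposition}
\begin{proof}
Put $h=(\log\beta)^2$ and let $q$ be the number of vertices of degree less than $h$.
By Lemma~\ref{lem:greedy} and Lemma~\ref{lem:lower},
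\begin{equation}\label{eqn:phi}
\min_v\phi_v(\beta)\geqslant\beta^{\,n-8q/17}e^{-o(n)}.
\end{equation}
Next, $\log(1+2d_v)\leqslant\log(2\beta)+(1+2d_v)/(2\beta)-1$.
Since $\sum_vd_v\leqslant n\beta$, the sum of $\log(1+2d_v)$ over the vertices of degree at least $h$ is at most $(n-q)\log(2\beta)+q+o(n)$.
Each other vertex contributes at most $\log(1+2h)=o(\log\beta)$.
Hence
\[
\prod_v(1+2d_v)\leqslant(2\beta)^n\beta^{-(1-o(1))q}e^{o(n)}.
\]
Combining these two bounds with Lemma~\ref{lem:vector} and Corollary~\ref{cor:small}, and using $\frac12-\frac8{17}=\frac1{34}$, we obtain
\begin{equation}\label{eqn:clower}
\log\frac{c}{s^n}+n\log2\geqslant\frac n2\log\frac\beta d+\left(\frac1{34}-o(1)\right)q\log\beta-o(n).
\end{equation}
In particular, $\kappa\geqslant-\log2$.

Let $\rho$ be the limiting eigenvalue distribution of $A/s$; its second moment is at most $1/2$.
Fix $\zeta$ with $\operatorname{Im}\zeta>0$.
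Because the second moments are bounded, $n^{-1}\log|\chi_G(s\zeta)/s^n|$ tends to $\Phi_\rho(\zeta)$.
Lemma~\ref{lem:cbound} with $\xi=s\zeta$ now gives $\kappa\leqslant\Phi_\rho(\zeta)$, so Lemma~\ref{lem:potential} applies.

Thus $\kappa=-\log2$, and \eqref{eqn:clower} yields $d=(1-o(1))\beta$ and $q\log\beta=o(n)$.
By Lemma~\ref{lem:vector} and \eqref{eqn:phi},
\[
\|\mathbf z\|^2\leqslant(s/2)^nd^{-n}e^{o(n)}=s^{-n}e^{o(n)}.
\]
The estimates for $\tr A_0^2$ and $\tr A_0^4$ follow from weak convergence and Lemma~\ref{lem:potential}.
Finally, $\|A/s-A_0\|_F^2\leqslant\tr(A/s)^2-\tr A_0^2=o(n)$.
The argument for $B$ is the same.
\end{proof}

Now we compare the trace and the norm of the totally positive integer polynomial $\prod_{j=1}^r(x-\mu_j^2)$.
Put $t_j=\mu_j^2/s^2$.

\begin{proposition}\label{pro:M}
We have $\log p=o(n)$, $k\log s=o(n)$, and $|\mu_1|\geqslant s^{-n}$.
Furthermore,
\[
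\sum_{j=2}^r(\sqrt{t_j}-1)^2=o(n)\qquad\text{and}\qquad\sum_{j=2}^r|\log t_j|=o(n).
\]
\end{proposition}
\begin{proof}
Let $\psi(t)=t-1-\log t$, which is nonnegative for $t>0$.
Since $\tr M^2\leqslant2nd=ns^2$, we have $\sum_{j\geqslant2}(t_j-1)\leqslant k+1$.
Also
\[
2\log p=2\log|\mu_1|+2(n-k-1)\log s+\sum_{j\geqslant2}(t_j-1)-\sum_{j\geqslant2}\psi(t_j).
\]
Therefore
\[
2\log p+\sum_{j\geqslant2}\psi(t_j)+(k+1)(2\log s-1)\leqslant2\log(|\mu_1|s^n).
\]
The three terms on the left are nonnegative, so $|\mu_1|\geqslant s^{-n}$.
By Corollary~\ref{cor:small} and Proposition~\ref{pro:AB}, the right side is at most $o(n)$, so each of these terms is $o(n)$.
Note that $2\log s-1\geqslant\log s$, because $s^2\geqslant32$.

The last two claims follow from the inequalities $(\sqrt t-1)^2\leqslant\psi(t)$ and
\[
|\log t|\leqslant\psi(t)+|t-1|\leqslant2\psi(t)+2\sqrt{\psi(t)},
\]
together with the Cauchy--Schwarz inequality.
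\end{proof}

\section{Rational matrices with small denominator}\label{sec:den}

The entries of an integer matrix satisfy $\sum Y_{vw}^2\leqslant\sum Y_{vw}^4$.
In this section we show that this inequality persists, approximately, for a bounded skew-symmetric matrix that is close to a rational matrix with small denominator.
The results here do not involve graphs.

\subsection{Denominators}

For a rational $n$-by-$n$ matrix $X$, we define the \textbf{denominator} $\den X$ to be the index in $\mathbb Z^n$ of the lattice $\Lambda_X=\{\mathbf a\in\mathbb Z^n\;|\;X\mathbf a\in\mathbb Z^n\}$.
Integer matrices have denominator $1$.

\begin{lemma}\label{lem:den}
Let $X$ and $Y$ be rational $n$-by-$n$ matrices.
\begin{enumerate}[(i)]
\item Both $\den(X+Y)$ and $\den(XY)$ are at most $\den X\cdot\den Y$.
\item The product of the nonzero singular values of $X$ is at least $1/\den X$.
\end{enumerate}
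\end{lemma}
\begin{proof}
For (i), use the lattices $\Lambda_X\cap\Lambda_Y$ and $\{\mathbf a\in\Lambda_Y\;|\;Y\mathbf a\in\Lambda_X\}$.
For (ii), let the columns of $C$ form a basis of $\Lambda_X$.
Every minor of $X$ is, up to sign, a minor of order $n$ of $\left(\begin{smallmatrix}I\\X\end{smallmatrix}\right)$.
Since $\left(\begin{smallmatrix}I\\X\end{smallmatrix}\right)C$ is an integer matrix and $|\det C|=\den X$, every nonzero minor of $X$ has absolute value at least $1/\den X$.
By the Cauchy--Binet formula, the product in (ii) is at least the absolute value of each minor of order $\operatorname{rank}X$.
\end{proof}

For a rational subspace $F$ of $\mathbb R^n$, let $\hgt(F)$ be the covolume of $F\cap\mathbb Z^n$ in $F$.
We use three standard facts (see \cite[Chapter 1]{Martinet}): $\hgt(F)\geqslant1$; $\hgt(F^\perp)=\hgt(F)$; and the orthogonal projection of $\mathbb Z^n$ onto $F$ is a lattice of covolume $1/\hgt(F)$.

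\begin{lemma}\label{lem:kernel}
Let $M$ be a symmetric integer matrix whose kernel $N$ has dimension $k$, and let $p$ be the absolute value of the product of its nonzero eigenvalues.
Let $A$ be an integer matrix of the same order with $\|A\|\leqslant\beta$, where $\beta\geqslant1$.
Let $P$ be the orthogonal projection onto $(N+AN)^\perp$.
Then $\den M^+\leqslant p^2$ and $\den P\leqslant p^2\beta^{2k}$.
\end{lemma}
\begin{proof}
Let $Q$ be the orthogonal projection onto $N^\perp$ and put $\Lambda=N\cap\mathbb Z^n$.
On $N^\perp$, the map $M$ multiplies volumes by $p$, and it sends $Q\mathbb Z^n$ into $N^\perp\cap\mathbb Z^n$.
Hence $\hgt(N)^2\leqslant p$.
The lattice $M(N^\perp\cap\mathbb Z^n)\oplus\Lambda$ has index $p\hgt(N)^2\leqslant p^2$ in $\mathbb Z^n$, and $M^+$ maps it into $\mathbb Z^n$.
This proves the first bound.

The covolume of $QA\Lambda$ is at most $\beta^k\hgt(N)/\hgt(N\cap\ker QA)\leqslant\beta^k\hgt(N)$.
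The lattice $\Lambda+A\Lambda$ meets $N$ in $\Lambda$, and its image under $Q$ is $QA\Lambda$.
Thus the subspace $F=N+AN$ satisfies $\hgt(F)\leqslant\beta^k\hgt(N)^2\leqslant\beta^kp$.
Finally, $(F\cap\mathbb Z^n)\oplus(F^\perp\cap\mathbb Z^n)$ has index $\hgt(F)^2$ in $\mathbb Z^n$, and $P$ maps it into $\mathbb Z^n$.
\end{proof}

\subsection{Negligible perturbations}

We now consider sequences of real $n$-by-$n$ matrices with $n\to\infty$.
Put $\ell(X)=\sum_j\log(1+\sigma_j(X))$.
We call $X$ \textbf{bounded} if $\|X\|=O(1)$ and \textbf{negligible} if $\ell(X)=o(n)$, and we write $X\simeq Y$ if $X-Y$ is negligible.
Since $\ell(X)\leqslant\sqrt n\,\|X\|_F$, a matrix with $\|X\|_F^2=o(n)$ is negligible.

\begin{lemma}\label{lem:negl}
\leavevmode
\begin{enumerate}[(i)]
\item Sums and products of negligible matrices are negligible, and so is the product of a negligible matrix and a bounded matrix, in either order.
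\item Suppose that $X\simeq Y$, where $Y$ is bounded.
Let $f$ be a continuous function on $[0,\infty)$ with $f(t)=O(\log t)$ as $t\to\infty$.
Then $\sum_jf(\sigma_j(X))=\sum_jf(\sigma_j(Y))+o(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use the inequalities \cite[Theorem 3.3.16]{HJ91}
\[
\sigma_{i+j-1}(X+Y)\leqslant\sigma_i(X)+\sigma_j(Y),\qquad\sigma_{i+j-1}(XY)\leqslant\sigma_i(X)\sigma_j(Y).
\]
Taking $i=j$ shows that $\ell(X+Y)$ and $\ell(XY)$ are at most $2\ell(X)+2\ell(Y)$.
Moreover, $\ell(XY)$ and $\ell(YX)$ are at most $\max\{1,\|Y\|\}\,\ell(X)$.
This proves (i).

For (ii), let $E=X-Y$ and choose a constant $C\geqslant\|Y\|$.
Fix $\eta>0$.
The number $b$ of singular values of $E$ that exceed $\eta$ is $o(n)$.
We have $\sigma_{j+b}(X)\leqslant\sigma_j(Y)+\eta$, and the same holds with $X$ and $Y$ exchanged.
So, if $f$ is bounded, increasing, and Lipschitz, then the two sums differ by $O(b+\eta n)$.
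As $\eta$ is arbitrary, (ii) holds for such $f$.
By taking differences and uniform limits, it holds for every continuous $f$ that is constant on $[C+1,\infty)$.

It remains to treat $f$ that vanishes on $[0,C+1]$.
In this case $f(\sigma_j(Y))=0$, and $\sigma_j(X)\leqslant C+\sigma_j(E)$ gives $f(\sigma_j(X))=O(\log(1+\sigma_j(E)))$.
Summing over $j$ completes the proof.
\end{proof}

\subsection{An inequality for the entries}

The proof of the next result applies an auxiliary function to the singular values, as Smyth~\cite{Smyth84} did for totally positive algebraic integers.
Here we apply it to all principal submatrices at once.

\begin{proposition}\label{pro:entries}
Let $Y$ be skew-symmetric with $\|Y\|\leqslant2$.
Suppose that $Y\simeq Z$, where $Z$ is rational and $\log\den Z=o(n)$.
Then
\[
\sum_{v,w}Y_{vw}^2\leqslant\sum_{v,w}Y_{vw}^4+o(n).
\]
\end{proposition}
\begin{proof}
For $T\subseteq\{1,\dots,n\}$, let $D_T$ be the diagonal $\{0,1\}$-matrix supported on $T$, and put $Y_T=D_TYD_T$ and $Z_T=D_TZD_T$.
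Define $f(t)=t^4-t^2$ for $0\leqslant t\leqslant1$ and $f(t)=2\log t$ for $t\geqslant1$.
Then $f(0)=0$ and
\[
2\log t\leqslant f(t)\leqslant t^4-t^2\qquad(t>0).
\]
Take any sequence of sets $T$.
By Lemma~\ref{lem:den}, we have $\sum_jf(\sigma_j(Z_T))\geqslant-2\log\den Z=-o(n)$.
Since $Z_T\simeq Y_T$, Lemma~\ref{lem:negl} gives
\begin{equation}\label{eqn:sub}
\|Y_T\|_F^2-\tr Y_T^4=\sum_j\left(\sigma_j(Y_T)^2-\sigma_j(Y_T)^4\right)\leqslant o(n).
\end{equation}
In particular, this holds for the set $T$ that maximises the left side, so \eqref{eqn:sub} is uniform in $T$.

Fix $\tau\in(0,1)$, and put each index into $T$ independently with probability $\tau$.
The diagonal of $Y$ is zero, so the expectation of $\|Y_T\|_F^2$ is $\tau^2\|Y\|_F^2$.
Write $\tr Y^4=S_2+S_3+S_4$, where $S_i$ is the sum of the terms $Y_{ab}Y_{bu}Y_{uv}Y_{va}$ with exactly $i$ distinct indices.
Then
\[
S_2=\sum_{v,w}Y_{vw}^4,\qquad0\leqslant S_3\leqslant2\sum_v\Big(\sum_wY_{vw}^2\Big)^2\leqslant32n,\qquad S_4\leqslant\tr Y^4\leqslant16n.
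\]
Hence the expectation of $\tr Y_T^4$ is $\tau^2S_2+\tau^3S_3+\tau^4S_4\leqslant\tau^2S_2+48\tau^3n$.
Averaging \eqref{eqn:sub} and dividing by $\tau^2$, we obtain $\|Y\|_F^2\leqslant S_2+48\tau n+o(n)$.
The result follows, since $\tau$ is arbitrary.
\end{proof}

\section{Nonexistence of counterexamples of large degree}\label{sec:nonexist}

In this section we return to the sequence of Section~\ref{sec:spectra} and derive a contradiction.

Let $\mathbf u_1,\dots,\mathbf u_r$ be orthonormal eigenvectors of $M$ for $\mu_1,\dots,\mu_r$, and let $N=\ker M$.
Write
\[
M^+=\mu_1^{-1}\mathbf u_1\mathbf u_1^\top+M_*,\qquad\text{where}\quad M_*=\sum_{j=2}^r\mu_j^{-1}\mathbf u_j\mathbf u_j^\top.
\]
Let $W$ be the symmetric matrix that acts as the identity on $N$ and multiplies each $\mathbf u_j$ by the sign of $\mu_j$.
Then $W^2=I$.
By Proposition~\ref{pro:M}, we have $\|M/s-W\|_F^2=o(n)$, and hence, by Proposition~\ref{pro:AB},
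\begin{equation}\label{eqn:W}
\|B_0-A_0-W\|_F^2=o(n).
\end{equation}
Since $\log(1+|t^{-1/2}-1|)\leqslant\frac12|\log t|$ for $t>0$, Proposition~\ref{pro:M} also gives
\begin{equation}\label{eqn:Mstar}
sM_*\simeq W\qquad\text{and}\qquad\|M_*\|\leqslant e^{o(n)}.
\end{equation}

The matrix $M^+$ has small denominator but one enormous eigenvalue.
The next lemma shows that this eigenvalue is cancelled by taking the commutator with $A$.
Let $P$ be the orthogonal projection onto $(N+AN)^\perp$, and define
\[
Z=P(M^+A-AM^+)P,\qquad Y=B_0A_0-A_0B_0.
\]

\begin{lemma}\label{lem:Z}
The matrix $Z$ is rational, $\log\den Z=o(n)$, and $Z\simeq Y$.
\end{lemma}
\begin{proof}
The matrices $P$ and $M^+$ are rational.
By Lemma~\ref{lem:den} and Lemma~\ref{lem:kernel}, we have $\den Z\leqslant p^8\beta^{4k}$.
Since $\beta=(\frac12+o(1))s^2$, Proposition~\ref{pro:M} shows that $\log\den Z=o(n)$.

Put $\mathbf g=P(A-\beta I)\mathbf u_1$.
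Then $Z=Z_1+Z_*$, where
\[
Z_1=\mu_1^{-1}\left((P\mathbf u_1)\mathbf g^\top-\mathbf g(P\mathbf u_1)^\top\right),\qquad Z_*=P(M_*A-AM_*)P.
\]
We have $P\simeq I$, because $\|I-P\|_F^2\leqslant2k=o(n)$.
We also have $A/s\simeq A_0$ and, by \eqref{eqn:W} and \eqref{eqn:Mstar}, $sM_*\simeq B_0-A_0$.
Hence Lemma~\ref{lem:negl} gives
\[
Z_*\simeq(B_0-A_0)A_0-A_0(B_0-A_0)=Y.
\]
It remains to show that $Z_1$ is negligible.
Its rank is at most $2$, so it suffices to prove that $\|\mathbf g\|/|\mu_1|\leqslant e^{o(n)}$.

Since $M\mathbf y=\mathbf z$, we can write
\[
\mathbf y=\mathbf y_0+a\mathbf u_1+M_*\mathbf z,\qquad\text{where $\mathbf y_0\in N$ and $a=\mathbf u_1^\top\mathbf z/\mu_1$}.
\]
By Lemma~\ref{lem:vector}, we have $1\leqslant\mathbf y^\top\mathbf z=a^2\mu_1+\mathbf z^\top M_*\mathbf z$.
The last term is $o(1)$, by Proposition~\ref{pro:AB} and \eqref{eqn:Mstar}.
Thus $a^2|\mu_1|\geqslant1/2$ for large $n$.

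Now apply $P(A-\beta I)$ to the expression for $\mathbf y$.
This matrix annihilates $\mathbf y_0$, and $(A-\beta I)\mathbf y=-\mathbf z$.
Therefore
\[
a\mathbf g=-P\mathbf z-P(A-\beta I)M_*\mathbf z,
\]
and so $\|a\mathbf g\|\leqslant(1+2\beta\|M_*\|)\|\mathbf z\|\leqslant e^{o(n)}\|\mathbf z\|$.
Using $\|\mathbf z\|^2\leqslant s^{-n}e^{o(n)}$ and $|\mu_1|\geqslant s^{-n}$, we conclude that
\[
\frac{\|\mathbf g\|}{|\mu_1|}\leqslant\frac{e^{o(n)}\|\mathbf z\|}{|a||\mu_1|}\leqslant\frac{\sqrt2\,e^{o(n)}\|\mathbf z\|}{\sqrt{|\mu_1|}}\leqslant e^{o(n)}.\qedhere
\]
\end{proof}

Next we show that $A_0$ and $B_0$ almost commute.

\begin{lemma}\label{lem:commute}
We have $\|Y\|_F^2=o(n)$.
\end{lemma}
\begin{proof}
By Proposition~\ref{pro:AB}, we have $\frac1n\sum_v(d_v-d)^2\leqslant\beta^2-d^2=o(d^2)$.
Call a vertex $v$ \textbf{typical} if
\[
d_v\leqslant1.01\,d,\qquad\|(A/s-A_0)\mathbf e_v\|\leqslant0.01,\qquad\|(B/s-B_0)\mathbf e_v\|\leqslant0.01.
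\]
By Markov's inequality and Proposition~\ref{pro:AB}, all but $o(n)$ vertices are typical.

Let $v$ and $w$ be typical.
The entry $(B_0A_0)_{vw}=(B_0\mathbf e_v)^\top(A_0\mathbf e_w)$ differs from $(BA)_{vw}/s^2$ by at most $0.03$, and $0\leqslant(BA)_{vw}\leqslant d_v\leqslant0.505\,s^2$.
Hence $(B_0A_0)_{vw}$ lies in $[-0.03,0.54]$, and likewise so does $(A_0B_0)_{vw}$.
It follows that $Y_{vw}^2\leqslant1/2$.

The matrix $Y$ is skew-symmetric and $\|Y\|\leqslant2$.
So the row and the column of a vertex that is not typical each contribute at most $16$ to $\sum Y_{vw}^4$.
Therefore
\[
\sum_{v,w}Y_{vw}^4\leqslant\tfrac12\|Y\|_F^2+o(n).
\]
On the other hand, by Lemma~\ref{lem:Z} and Proposition~\ref{pro:entries}, the left side is at least $\|Y\|_F^2-o(n)$.
\end{proof}

Now we can prove the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $S=A_0+B_0$ and $X=B_0-A_0$.
Both matrices are symmetric and bounded.
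Expanding $A_0=(S-X)/2$ and $B_0=(S+X)/2$ gives
\begin{equation}\label{eqn:four}
8(\tr A_0^4+\tr B_0^4)=\tr S^4+4\tr(S^2X^2)+2\tr(SXSX)+\tr X^4.
\end{equation}
By Proposition~\ref{pro:AB}, the left side is $6n+o(n)$.

By \eqref{eqn:W}, we have $\|X^2-I\|_F^2=o(n)$.
Hence $\tr X^2$ and $\tr X^4$ are both $n+o(n)$, and
\[
\tr(S^2X^2)=\tr S^2+o(n),\qquad\tr S^2=2\tr A_0^2+2\tr B_0^2-\tr X^2=n+o(n).
\]
Since $XS-SX=2Y$, Lemma~\ref{lem:commute} gives $\tr(SXSX)=\tr(S^2X^2)+o(n)$.
Finally, $\tr S^4\geqslant(\tr S^2)^2/n=n+o(n)$.
Thus the right side of \eqref{eqn:four} is at least $8n+o(n)$, which is a contradiction.
\end{proof}

Corollary~\ref{cor:main} follows on taking $\delta_0=\max\{16,\Delta_0\}$.

\section{Concluding remarks}

By Theorem~\ref{thm:main}, a counterexample to the polynomial reconstruction problem must have a vertex of degree at most $15$ or have maximum degree less than $\Delta_0$.
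Our proof passes to a limit, and we have not computed a value for $\Delta_0$.

The number $16$ comes from Lemma~\ref{lem:greedy}, and we have not tried to optimise it.
Some such hypothesis is needed for our argument.
The Perron vector decays geometrically along a long pendant path, so $\min_v\phi_v(\beta)$ can be far smaller than $\beta^n$, and then the bound on $\|\mathbf z\|$ in Lemma~\ref{lem:vector} is too weak.
For graphs of bounded degree, the error terms in Section~\ref{sec:spectra} are no longer $o(n)$, and sharper estimates would be required.

Lastly, a balanced and an unbalanced signed cycle of the same order have the same polynomial deck but different characteristic polynomials (see \cite{SS23,Spier}).
A complete solution must therefore use the nonnegativity of adjacency matrices.
In our argument it enters first through the Perron vector, which, unlike the other eigenvectors, is determined by its angles with no ambiguity of signs.

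\end{document}
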